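\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\gFL}{\widehat M}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
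\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Complex-valued mKdV beyond blow-up]{Global meromorphic continuation and generic blow-up for the complex-valued mKdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 35B44, 37K10}
\keywords{Complex-valued mKdV equation, Blow-up, Tau function, Fourier-Lebesgue space, Modulation space}

\begin{abstract}
Complex-valued solutions of the modified Korteweg-de Vries equation on the line can blow up in finite time. We describe their singularities for arbitrary data in $H^{1/4}$, and more generally in the spaces $\gFL^{s(r)}_{r,q}$, $q<\infty$, of the local theory. Every solution has a canonical continuation to all times. It depends meromorphically on the data, and at each time it has finitely many simple poles with integer residues. Blow-up occurs exactly when a pole appears, and this happens for an open dense set of data. The main step is to write every datum as the dressing of a small one by a formal Gevrey series.
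\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global behaviour of \emph{complex-valued} solutions of the modified Korteweg-de Vries (mKdV) equation
\begin{equation}\label{eq:mkdv}
\begin{cases}\partial_tu+\partial_x^3u=6u^2\partial_xu,\quad (x,t)\in\R^2,\\ u(x,0)=u_0(x).\end{cases}
\end{equation}
Multiplying $u$ by a constant replaces $6$ by any nonzero number. Real and purely imaginary solutions correspond to the defocusing and the focusing real equation. The scaling $u\mapsto\la u(\la x,\la^3t)$ preserves \eqref{eq:mkdv} and the $\dot H^{-1/2}$ norm.

The local theory is well developed. Kenig, Ponce and Vega \cite{KPV} proved local well-posedness (LWP) in $H^{1/4}$. Fourier-Lebesgue spaces were treated in \cite{Gr,GV} and modulation spaces in \cite{CG,OW}. Chen, Guo and Huang \cite{CGH} unified these results using the norms
\[
\|f\|_{\gFL^s_{r,q}}=\Big\|\jb{k}^s\|\wh f\|_{L^{r'}([k,k+1])}\Big\|_{\ell^q_k(\Z)} .
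\]
They proved LWP for $1<r\le2$, $r'\le q\le\infty$ and $s\ge s(r):=\frac12-\frac1{2r}$, and showed that the solution map is not $C^3$ below $s(r)$. Note that $\gFL^{s(2)}_{2,2}=H^{1/4}$.

Much less is known beyond the local existence time. The real equations are globally well-posed in $H^\sigma$ for $\sigma>-1/2$ \cite{HKV}. For complex data the conservation laws are not coercive, and Bona, Vento and Weissler \cite{BVW} found explicit solutions which blow up when a pole reaches the real axis. An earlier example for the complex KdV equation, continued past its singularity, is due to Birnir \cite{Bi}. Alejo and Mu\~noz \cite{AM} controlled an open set of $H^1$ solutions near complex solitons, away from a discrete set of times. Domrin \cite{D1,D2} proved that local \emph{holomorphic} solutions of soliton equations extend meromorphically in $x$. For the nonlocal NLS equation, Rybalko and Shepelsky \cite{RS} continued a class of solutions in a weighted space past blow-up by inverse scattering. These works use explicit solutions, analyticity or spatial decay. To our knowledge, it was not known for general data, even in $H^\infty$, how a solution of \eqref{eq:mkdv} can blow up, whether it can be continued, or how common blow-up is.

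We answer these three questions at the regularity of the local theory. Throughout,
\[
X=\gFL^{s(r)}_{r,q}(\R),\qquad 1<r\le2,\quad r'\le q<\infty,
\]
and $(T_-,T_+)$ is the maximal interval of existence in $X$. We put $X^\infty=\{f:\partial_x^jf\in X\text{ for all }j\ge0\}$, which is $H^\infty$ when $r=2$. Our main result is the following.

\begin{thm}\label{th1}
To every $u_0\in X$ one can assign a set $\Sigma=\Sigma(u_0)\subset\R^2$, with time slices $\Sigma_t$, and distributions $u(t)$ on $\R\setminus\Sigma_t$, $t\in\R$, with the following properties.
\begin{enumerate}
\item The set $\Sigma\cap\{|t|\le T\}$ is compact for every $T$, and every $\Sigma_t$ is finite. For each $t$ we have $u(t)=w+v$, where $w\in X$, the function $v$ is continuous on $\R\setminus\Sigma_t$, and
\[
\lim_{x\to x_0}(x-x_0)v(x)=n(x_0,t)\in\Z\setminus\{0\}\qquad\text{for all }x_0\in\Sigma_t .
\]
\item The component of $0$ in $\{t:\Sigma_t=\emptyset\}$ is $(T_-,T_+)$, and there $u$ is the solution of \eqref{eq:mkdv}. Whenever $\Sigma_{t_1}=\emptyset$, we have $u(t_1)\in X$, and the continuation assigned to $u(t_1)$ is $u(t_1+\cdot)$.
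\item Let $\chi\in C_c^\infty(\R)$ equal $1$ near $\Sigma_{t_*}(u_*)$. For $(t,u_0)$ near $(t_*,u_*)$, the map $(t,u_0)\mapsto(1-\chi)u(t)\in X$ is well defined, continuous, and holomorphic in $u_0$.
\item For each $(x,t)\in\R^2$ the function
\begin{equation}\label{phi}
\phi(x,t;u_0)=\exp\Big(\int_0^xu(y,t)\,dy+\int_0^t(2u^3-u_{xx})(0,t')\,dt'\Big),
\end{equation}
defined for $u_0\in X^\infty$ small in $X$, extends to a meromorphic function of $u_0\in X$. On the open set $\{(x,t)\notin\Sigma(u_0)\}$ it is jointly continuous and nonzero, and $u=\partial_x\log\phi$.
\end{enumerate}
\end{thm}

By (1) and (2), the formation of finitely many simple poles is the only way in which a solution can break down. By (4) and the identity theorem, the continuation is determined by the small solutions. For smooth data we can describe the solution near a singularity.

\begin{thm}\label{th2}
Let $u_0\in X^\infty$. Then $u$ is a smooth solution of the mKdV equation on $\R^2\setminus\Sigma$.
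\begin{enumerate}
\item Near a point $(x_0,t_0)\in\Sigma$ with residue $n$,
\[
u(x,t)=\sum_{j=1}^{n(n+1)/2}\frac1{x-x_j^+(t)}-\sum_{j=1}^{n(n-1)/2}\frac1{x-x_j^-(t)}+h(x,t),
\]
where $h$ is smooth and the $x_j^\pm$ are continuous complex-valued functions with $x_j^\pm(t_0)=x_0$.
\item For almost every $z\in\C$, the set $\Sigma(zu_0)$ is discrete. At each of its points $n=\pm1$, and the single pole crosses the real axis transversally. In particular the solution with datum $zu_0$ leaves $X$ only at isolated times $t_0$, and $\|u(t)\|_{L^\infty}\sim|t-t_0|^{-1}$ near each of them.
\end{enumerate}
\end{thm}

\begin{thm}\label{th3}
For every $s\ge s(r)$, the set of data with $T_-$ and $T_+$ both finite contains an open dense subset of $\gFL^s_{r,q}$. In particular this holds in $H^s$ for every $s\ge1/4$.
\end{thm}

Theorem \ref{th1} also answers, for $q<\infty$, the question on real solutions raised in \cite[Remark 1]{CGH}. The case $r=2$ is due to Oh and Wang \cite{OW}.

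\begin{cor}\label{cor}
If $T_+<\infty$, then $\|u(t)\|_{H^\sigma}\to\infty$ as $t\uparrow T_+$ for every $\sigma>-1/2$. The focusing and defocusing real mKdV equations are globally well-posed in $X$.
\end{cor}

\begin{rem}
If $s>s(r)$, then $\gFL^s_{r,\infty}\subset\gFL^{s(r)}_{r,q}$ for large $q$. So Theorem \ref{th1} covers all the data of \cite{CGH} except at the corner $(s,q)=(s(r),\infty)$, which we do not treat. The collision of four poles observed in \cite{BVW} is the case $|n|=2$ of Theorem \ref{th2}.
\end{rem}

The proof uses the dressing method of Zakharov and Shabat \cite{ZS} (see also \cite{TU}) and the tau functions of Sato, Segal and Wilson \cite{SW}. For analytic solutions, the finite order of vanishing of tau functions goes back to \cite{SW}. The idea of dressing by divergent Gevrey series is due to Domrin \cite{D1,D2}, who applied it to the zero solution to obtain holomorphic solutions. Singularities of the complex Burgers equation were studied as zeros of a complex function of $(x,t)$ in \cite{PS}. The new ingredient here is Proposition \ref{prop:main}, a nonlinear frequency decomposition: \emph{every} $u_0\in X$ is a Gevrey dressing of a datum which is small in $X$. The small datum carries all the roughness and has a long lifespan. The large part is then evolved by solving a linear Fredholm equation.

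\section{Preliminary}

In Sections 2--5 we write $p=r'\ge2$, $s=s(r)=\frac1{2p}$ and $\nu=\frac3{4p}$. We fix a time $T\ge1$. Implicit constants may depend on $r,q,T$. We denote by $P_{\le N}$ and $P_{>N}$ the sharp Fourier cutoffs to $|\xi|\le N$ and $|\xi|>N$, and by $P_0$ a smooth cutoff to $|\xi|\les1$. Data in $X^\infty$ are called smooth.

\begin{lem}[LWP, Theorem 1.1 and Section 2 of \cite{CGH}]\label{lem:lwp}
For every $R$ there is $\delta>0$ such that each $u_0$ with $\|u_0\|_X<R$ has a solution in $C([-\delta,\delta];X)$. It is unique in the Bourgain space $\wh X^{s,1/r+}_{r,q}$ restricted to this interval. It is obtained by contraction from a trilinear estimate, and hence depends holomorphically on $u_0$.
\end{lem}

Iterating the lemma near the zero solution, we find $\e_T>0$, nonincreasing in $T$, such that data with $\|w_0\|_X<\e_T$ have solutions on $[-T,T]$ with
\begin{equation}\label{small}
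\|w(t)\|_X\le C_T\|w_0\|_X\le c_*.
\end{equation}
Here $c_*=c_*(r,q)$ is a small constant fixed in Lemma \ref{lem:S}. A function is in $X^\infty$ exactly when its translates depend smoothly on the translation parameter in $X$. Hence the flow preserves $X^\infty$. Conversely, a classical solution in $C(I;X^\infty)$ belongs to $C^\infty(I;X^\infty)$, so it lies locally in the Bourgain space and is the solution of Lemma \ref{lem:lwp}.

We use the auxiliary norms
\[
\|u\|_Y=\|\jb\xi^{-\nu}\wh u\|_{L^p},\qquad \|b\|_Z=\|\jb\xi^{1-\nu}\wh b\|_{L^p},\qquad \|a\|_{\cW}=\|a\|_{L^\infty}+\|a'\|_{L^1}+\|a''\|_{L^1},
\]
and the sum space $A=\cW+Z$. From the elementary bound
\begin{equation}\label{sum}
\sum_{k\in\Z}\jb{k-\xi_0}^{-3/4}\jb k^{-1/2}\les\jb{\xi_0}^{-1/4}
\end{equation}
we get $\|e^{i\xi_0x}u\|_Y\les\|u\|_X$ uniformly in $\xi_0\in\R$. With H\"older's inequality this gives
\begin{equation}\label{embed}
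Z\subset X\subset Y\subset H^{-\frac12+\frac1{8p}},\qquad Z\subset\mathcal FL^1,\qquad A\subset C([-\infty,\infty]).
\end{equation}
In particular, elements of $Y$ have continuous primitives. Also $\|a'\|_Y\les\|a\|_A$ and $\|b\|_Z\sim\|b\|_Y+\|b'\|_Y$.

\begin{lem}[Product estimates]\label{lem:prod}
Up to an equivalent norm, $A$ is a Banach algebra. An element of $A$ without zeros on $[-\infty,\infty]$ is invertible. The product and the operator $\cI(u,b)(x)=\int_{-\infty}^xub$ extend by density, with
\[
\|au\|_Y\les\|a\|_A\|u\|_Y,\qquad\|ab\|_Z\les\|a\|_A\|b\|_Z,\qquad\|\cI(u,b)\|_A\les\|u\|_Y\|b\|_Z .
\]
\end{lem}

\begin{proof}
Let $a\in Z$ and consider $\int\wh a(\xi-\eta)\wh u(\eta)\,d\eta$. The region $\jb\eta\le2\jb\xi$ is handled by Young's inequality, since $\wh a\in L^1$. In the other region $\jb{\xi-\eta}\sim\jb\eta$, and H\"older's inequality gives the bound $\jb\xi^{2\nu-2/p}\|a\|_Z\|u\|_Y$. This suffices because $\jb\xi^{\nu-2/p}\in L^p$. For $a\in\cW$, write $a=a(-\infty)+\int a'(y)1_{(y,\infty)}\,dy$. Multiplication by $1_{(y,\infty)}$ is bounded on $Y$ uniformly in $y$, because the Hilbert transform is bounded on $L^p$ with the $A_p$ weight $\jb\xi^{-3/4}$ \cite{HMW}. This proves the first estimate. The second follows by the Leibniz rule. Since $\cW$ is an algebra, so is $A$.

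For the third estimate, $\partial_x^{-1}(1-P_0)$ maps $Y$ to $Z$. Decomposing $u$ and $b$ into unit frequency intervals and using $p\ge2$, we get
\[
\|P_0(ub)\|_{W^{1,1}}\les\sum_{|k+l|\les1}\|\wh u\|_{L^2([k,k+1])}\|\wh b\|_{L^2([l,l+1])}\les\|\jb k^{2\nu-1}\|_{\ell^{p/(p-2)}}\|u\|_Y\|b\|_Z .
\]
The sequence norm is finite since $\nu<1/p$. So the primitive of $P_0(ub)$ is in $\cW$.

Finally, the algebra $\{a:a'\in C_c^\infty\}$ is dense in $A$ and contains the inverses of its nowhere vanishing elements. On it, every character of $A$ is therefore bounded by the supremum norm. Hence every character is an evaluation at a point of $[-\infty,\infty]$, and Gelfand's theorem gives the invertibility.
\end{proof}

Let $\B$ be the Banach algebra of $2\times2$ matrices with diagonal entries in $A$ and off-diagonal entries in $Z$. Put $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
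\[
U_u=\la\sigma_3+u\sigma_1,\qquad V_u=(2u^2-4\la^2)U_u-u_{xx}\sigma_1+2\la u_x\sigma_1\sigma_3 .
\]
The mKdV equation is equivalent to $\partial_tU_u-\partial_xV_u+[U_u,V_u]=0$. The solution of $\partial_x\cT=U_u\cT$ equal to $I$ at $x=y$ is
\begin{equation}\label{transfer}
\cT_u(x,y)=e^{\Theta(x)\sigma_1}\sum_{n\ge0}\la^n\int_y^x\!\int_y^{x_1}\!\!\cdots\!\int_y^{x_{n-1}}\sigma_3e^{2\Theta(x_1)\sigma_1}\cdots\sigma_3e^{2\Theta(x_n)\sigma_1}\,dx_n\cdots dx_1,
\end{equation}
where $\Theta(x)=\int_y^xu$. This formula defines $\cT_u$ whenever $\Theta$ is continuous, and it is stable under uniform convergence of $\Theta$. On compact intervals the coefficient of $\la^n$ is bounded by $C^{n+1}|x-y|^n/n!$. As $x\to y$ it equals $(x-y)^n(\sigma_3^n+o(1))/n!$.

Next we introduce formal series. Put $\theta=4T^{1/3}$ and $\vartheta=2^{-100}/\theta$. A series $F=\sum_{n\in\Z}[F]_n\la^n$ is of \emph{class $j$} if, for some $C$,
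\[
\|[F]_n\|\le C(2^j\theta)^n(n!)^{-1/3},\qquad\|[F]_{-n}\|\le C(2^j\vartheta)^n(n!)^{1/3}\qquad(n\ge0).
\]
The coefficients may be vectors, matrices or elements of $\B$. Let $\Pi_+F$ be the part with $n\ge0$ and $\Pi_-F=F-\Pi_+F$. We call $F$ \emph{entire} if $\Pi_-F=0$, and write $F=O(\la^{-1})$ if $\Pi_+F=0$. A matrix series is \emph{symmetric} if $F(-\la)=\sigma_1F(\la)\sigma_1$. The inequalities $n!\,k!\le(n+k)!\le2^{n+k}n!\,k!$ give two rules for series of class $j\le40$:
\begin{itemize}
\item the product of two such series converges absolutely and is of class $j+1$;
\item multiplying $F$ by such a series with no positive powers does not increase the class of $\Pi_+F$.
\end{itemize}
All products below stay in this range, so they are associative. By Cauchy's estimates, an entire function bounded by $Ce^{6T|\la|^3}$ is of class $0$. Convergence of series means convergence of each coefficient, with a uniform class bound. Products are continuous in this sense.

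\begin{defn}\label{def}
A \emph{dressing pair} for $u_0\in X$ consists of $w_0\in X$ with $\|w_0\|_X<\e_T$ and a symmetric series $g=I+O(\la^{-1})$ of class $20$ with coefficients in $\B$, such that $\det g=1$ and
\begin{equation}\label{intertwine}
\partial_xg=U_{u_0}g-gU_{w_0}.
\end{equation}
If $u_0$ is not smooth, we also require $(w_0,g)$ to be a limit of dressing pairs for smooth data converging to $u_0$ in $X$.
\end{defn}

Write
\begin{equation}\label{form}
g=\begin{pmatrix}a(\la)&b(-\la)\\ b(\la)&a(-\la)\end{pmatrix}
\end{equation}
with $a=1+\sum_{k\ge1}a_k\la^{-k}$ and $b=\sum_{k\ge1}b_k\la^{-k}$. With $v_k=u_0-(-1)^kw_0$, equation \eqref{intertwine} becomes
\begin{equation}\label{rec}
2b_1=u_0-w_0,\qquad a_k'=v_kb_k,\qquad b_k'+2b_{k+1}=v_ka_k\qquad(k\ge1).
\end{equation}
Suppose that one of $u_0,w_0$ is smooth. Then \eqref{rec} and Lemma \ref{lem:prod} show, by induction on $j$, that $\partial_x^ja_k\in A$ and $\partial_x^jb_k\in Z$ for all $j,k$. So both are smooth. This induction preserves continuous or holomorphic dependence on parameters. We refer to it as the \emph{bootstrap}.

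The proof of Theorem \ref{th1} rests on the following decomposition.

\begin{prop}\label{prop:main}
Let $\e>0$ be sufficiently small depending on $T$, and let $N,R\ge1$. Every $u_0$ in
\[
\cO=\{u_0\in X:\ \|u_0\|_X<R,\ \|P_{>N}u_0\|_X<\e\}
\]
has a dressing pair with $\|w_0\|_X\le2\e$ and with $g$ of class $0$, uniformly on $\cO$. The function $w_0$ and the coefficients of $g$ are holomorphic in $u_0$, and $(w_0,g)=(0,I)$ when $u_0=0$.
\end{prop}

The sets $\cO$ are open and convex. Since $q<\infty$, they increase to $X$ as $N,R\to\infty$.

\begin{rem}
Solving \eqref{intertwine} on a circle $|\la|=\text{const}$ means inverting $\partial_x+2\la$, whose symbol vanishes at two points of the circle. We avoid this by letting the radius grow with the index $k$. The growth $e^{CT|\la|^3}$ of the time evolution permits a radius $\rho\sim k^{1/3}$. This spreads the resonance over a frequency interval of length $\rho^{-1/2}$, and the resulting loss is exactly compensated when $s=s(r)$. The same interval length appears in the counterexample of \cite[Section 5]{CGH}.
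\end{rem}

\section{Linear estimates}

In this section we prove the estimates needed for Proposition \ref{prop:main}, and a bound for the time evolution of the Lax pair. Let $K\ge2$ be a large parameter, on which implicit constants do not depend. For $k\ge1$ set
\begin{gather*}
\rho_k=(K^3+\vartheta^3k)^{1/3},\qquad\delta_k=\rho_k^{-1/2},\qquad m_k=\prod_{1\le j<k}\frac{\rho_j}2,\\
d_k(\xi)=\delta_k+\big||\xi|-\rho_k\big|,\qquad\mu_k(\xi)=\delta_k^{\nu-1/p}d_k(\xi)^{-\nu},\\
\|u\|_{Y_k}=\|\mu_k\wh u\|_{L^p},\qquad\|b\|_{Z_k}=\|d_k\mu_k\wh b\|_{L^p},\qquad\|a\|_{A_k}=\|a(\cdot/\delta_k)\|_A .
\end{gather*}

\begin{lem}\label{lem:scaled}
Uniformly in $k$, we have
\begin{gather}
\|au\|_{Y_k}\les\|a\|_{A_k}\|u\|_{Y_k},\qquad\|\cI(u,b)\|_{A_k}\les\|u\|_{Y_k}\|b\|_{Z_k},\label{s1}\\
\|u\|_{Y_k}\les\|u\|_X,\qquad\|P_{\le N}u\|_{Y_k}\les K^{-\frac1{8p}}\|u\|_X\quad\text{if }K>N+1,\label{s2}\\
\delta_k\|a\|_A\les\|a\|_{A_k}\les\rho_k^{\frac1{8p}}\|a\|_A,\qquad\|b\|_Z\les\rho_k^2\|b\|_{Z_k}.\label{s3}
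\end{gather}
\end{lem}

\begin{proof}
We drop the index on $\rho,\delta,d,\mu$, and note that $\delta^{\nu-1/p}=\rho^{1/(8p)}$. The $Y_k$ norm of $u$ is comparable to the larger of the two $Y$ norms of $\delta^{-1}(e^{\pm i\rho x}u)(\cdot/\delta)$. If $\wh b$ is supported in $\pm\xi\ge0$, its $Z_k$ norm is comparable to the $Z$ norm of $(e^{\mp i\rho x}b)(\cdot/\delta)$. So \eqref{s1} follows from Lemma \ref{lem:prod}.

On $||\xi|-\rho|\le1$ we have $\mu\le\delta^{-1/p}=\rho^s$, so this region contributes $O(\|u\|_X)$ to $\|u\|_{Y_k}$. By \eqref{sum}, the rest contributes $O(\rho^{\frac1{8p}-\frac1{4p}}\|u\|_X)$. This proves \eqref{s2}.

Let $\wt a=a(\cdot/\delta)$. Then $\|\wt a\|_Z\sim\delta^{\nu-1/p}\|(\delta+|\xi|)^{1-\nu}\wh a\|_{L^p}$ and $\|a\|_\cW\le\|\wt a\|_\cW$. This gives the lower bound for $\|a\|_{A_k}$, and the upper bound for the $Z$ component. For $a\in\cW$ we have $\|P_0\wt a\|_\cW\les\|a\|_\cW$ and
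\[
\|(1-P_0)\wt a\|_Z\les\|\jb\xi^{-\nu}\jb{\delta\xi}^{-1}\|_{L^p}\|a\|_\cW\les\delta^{\nu-1/p}\|a\|_\cW .
\]
The last bound in \eqref{s3} follows from $\jb\xi\les\rho^{3/2}d$.
\end{proof}

For sequences $F=(F_k)_{k\ge1}$ put $\|F\|_{\mathbf Y}=\big\|m_k^{-1}\|F_k\|_{Y_k}\big\|_{\ell^2_k}$, and define $\mathbf Z$ and $\mathbf A$ in the same way. The next lemma is the key estimate.

\begin{lem}\label{lem:key}
There is a linear operator $\cG$ such that $b=\cG F$ solves $b_k'+2b_{k+1}=F_k$ for all $k\ge1$, and
\[
\|b\|_{\mathbf Z}\les\|F\|_{\mathbf Y},\qquad\|b_1\|_X\les K^{-1/4}\|F\|_{\mathbf Y}.
\]
\end{lem}

\begin{proof}
Fix $\xi$ and put $\beta_k=\wh b_k(\xi)/m_k$, $f_k=\wh F_k(\xi)/m_k$. The equation is $i\xi\beta_k+\rho_k\beta_{k+1}=f_k$. Let $k_0$ be the least index with $\rho_{k_0}\ge|\xi|$. We set $\beta_{k_0}=0$ and solve in both directions from $k_0$. Then $|\beta_k|\le\sum_j\mathsf G_{kj}|f_j|$, where
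\[
\mathsf G_{kj}=\frac1{\rho_j}\prod_{j<i<k}\frac{|\xi|}{\rho_i}\quad(k_0\le j<k),\qquad\mathsf G_{kj}=\frac1{|\xi|}\prod_{k\le i<j}\frac{\rho_i}{|\xi|}\quad(k\le j<k_0),
\]
and $\mathsf G_{kj}=0$ otherwise. Put
\[
L_i=\max(\rho_i,|\xi|),\qquad e_i=d_i/L_i\le2,\qquad D_{jk}=\sum_{\min(j,k)\le i\le\max(j,k)}e_i .
\]
Each factor in the products equals $1-(d_i-\delta_i)/L_i$. This is at most $\exp(-e_i/2)$ unless $d_i<2\delta_i$. For the exceptional indices $\rho_i\sim|\xi|$. There are $O(|\xi|^{3/2})$ of them, since $\rho_{i+1}-\rho_i\sim\rho_i^{-2}$, and each has $e_i\les|\xi|^{-3/2}$. Therefore
\[
\mathsf G_{kj}\les L_j^{-1}\exp(-D_{jk}/2).
\]

The weights vary slowly with respect to $D_{jk}$. Indeed, $\rho_{i+1}^{3/2}-\rho_i^{3/2}\le\rho_i^{-3/2}\les e_i$, so $|\rho_k^{3/2}-\rho_j^{3/2}|\les D_{jk}$. It follows that
\[
\rho_k/\rho_j\les1+D_{jk},\qquad|\rho_k-\rho_j|\les D_{jk}\delta_j,\qquad d_k/d_j\les1+D_{jk}
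\]
for all $j,k$. Hence $L_k/L_j$, $e_k/e_j$ and $\mu_k/\mu_j$ are $O((1+D_{jk})^C)$, and we obtain
\begin{equation}\label{kernel}
d_k\mu_k|\beta_k|\les\sum_je_k\exp(-D_{jk}/3)\,\mu_j|f_j| .
\end{equation}
Moreover, comparison with an integral gives
\begin{equation}\label{mass}
\sum_je_k\exp(-D_{jk}/3)\les\sum_je_j\exp(-D_{jk}/4)\les1 .
\end{equation}
The kernel in \eqref{kernel} decreases as $j$ moves away from $k$ on either side. So the right side of \eqref{kernel} is bounded by a constant times the discrete Hardy-Littlewood maximal function of $(\mu_j|f_j|)_j$ at $k$, uniformly in $\xi$. This maximal operator is bounded on $\ell^2_kL^p_\xi$ by the Fefferman-Stein inequality \cite{FS}. The first estimate follows.

For the second, note that $\beta_1=0$ if $|\xi|\le\rho_1$. If $|\xi|>\rho_1$, then $e_1=d_1/|\xi|$. By \eqref{kernel}, \eqref{mass} and Cauchy-Schwarz, $d_1\mu_1|\beta_1|\les e_1^{1/2}\|\mu_jf_j\|_{\ell^2_j}$. Since $s,\nu<1/2$, this gives
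\[
|\xi|^s|\beta_1|\les|\xi|^{s-\frac12}d_1^{\nu-\frac12}\delta_1^{\frac1p-\nu}\|\mu_jf_j\|_{\ell^2_j}\le\rho_1^{s-\frac12}\delta_1^{\frac1p-\frac12}\|\mu_jf_j\|_{\ell^2_j}=\rho_1^{-1/4}\|\mu_jf_j\|_{\ell_j^2}.
\]
We take the $L^p_\xi$ norm, and use Minkowski's inequality and $q\ge p\ge2$.
\end{proof}

The matrix $V_w$ has no pointwise meaning for $w\in X$. We can nevertheless solve the time part of the Lax pair.

\begin{lem}\label{lem:S}
Let $\|w_0\|_X<\e_T$ and $|t|\le T$. There is a symmetric entire $\B$-valued function $\la\mapsto S(\cdot,t,\la)$ with
\[
\det S=1,\qquad\|S(\cdot,t,\la)\|_\B\les e^{5T|\la|^3},\qquad S(-\infty,t,\la)=e^{-4\la^3t\sigma_3}.
\]
It is continuous in $(t,\la,w_0)$ and holomorphic in $w_0$. For smooth $w_0$ it solves $\partial_tS=V_wS$, $S|_{t=0}=I$.
\end{lem}

\begin{proof}
Let $\|w\|_X\le c_*$, $|\Re\la|>1/2$ and $\xi_0=-2\Im\la$. Then $|i\xi+2\la|\ge\jb{\xi-\xi_0}$. Consider
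\[
a=1+\cI(w,b),\qquad b=(\partial_x+2\la)^{-1}(wa).
\]
By Lemma \ref{lem:prod}, $\|e^{-i\xi_0x}b\|_Z\les c_*\|a\|_A$ and $\|\cI(w,b)\|_A\les c_*^2\|a\|_A$, with constants depending only on $r,q$. For small $c_*$ a Neumann series gives a solution, holomorphic in $(\la,w)$, with $\|a\|_A\les1$ and $\|b\|_Z\les\jb\la$. The matrix $M=M[w]$ built from $a,b$ as in \eqref{form} satisfies $M_x=U_wM-\la M\sigma_3$ and $M(-\infty)=I$. Hence $\det M=1$.

Let $w$ be a smooth solution obeying \eqref{small}, and define $S$ by the ordinary differential equation. The matrix $M_t-V_wM-4\la^3M\sigma_3$ solves the same equation in $x$ as $M$. So it equals $Me^{\la x\sigma_3}Ce^{-\la x\sigma_3}$ with $C$ independent of $x$. It is bounded and vanishes at $-\infty$, which forces $C=0$. Thus
\begin{equation}\label{S1}
S(\cdot,t,\la)=M[w(t)]\,e^{-4\la^3t\sigma_3}M[w_0]^{-1},\qquad|\Re\la|>1/2 .
\end{equation}
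On the lines $\la=\pm1+iy$, the $\B$ norm of $e^{13T\la^2}S$ is therefore $O(\jb y^2e^{-Ty^2})$. For fixed $(x,t)$ this function is entire of finite order, so it is bounded between the lines by the Phragm\'en-Lindel\"of principle. Cauchy's formula gives
\begin{equation}\label{S2}
S(\cdot,t,\la)=\frac1{2\pi i}\int_{\partial\{|\Re z|<1\}}S(\cdot,t,z)\,e^{13T(z^2-\la^2)}\frac{dz}{z-\la},\qquad|\Re\la|<1 .
\end{equation}
For general $w_0$ we define $S$ by \eqref{S1} and \eqref{S2}, where the integral converges in $\B$. The two formulas agree on the overlap by density. We get the bound from \eqref{S1} for $|\Re\la|\ge3/4$, and from \eqref{S2} otherwise. The dependence on the parameters is clear from the formulas, and the identities follow by density.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}

Let $u_0\in\cO$. We first treat $w_0$ as a free parameter with $\|w_0\|_X<4\e$, and put $v_k=u_0-(-1)^kw_0$. We take $K>2N$ large depending on $\e,N,R$. Then \eqref{s2} gives $\|v_k\|_{Y_k}\les\e$ for all $k$. We write $va=(v_ka_k)_k$.

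The sequence $b^0_k=\frac12(-\frac12\partial_x)^{k-1}P_{\le N}u_0$ solves $(b^0_k)'+2b^0_{k+1}=0$, and $\|b_k^0\|_Z\le C_{N,R}(N/2)^{k-1}$. Put $a^0_k=\cI(v_k,b^0_k)$. Since $m_k\ge(K/2)^{k-1}$, Lemma \ref{lem:prod} and \eqref{s3} give
\[
\|a^0\|_{\mathbf A}\le C_{N,R}\big\|\rho_k^{\frac1{8p}}(N/K)^{k-1}\big\|_{\ell^2_k}\le C_{N,R}K^{1/16}.
\]
By \eqref{s1} and Lemma \ref{lem:key}, the operator $(\mathcal La)_k=\cI(v_k,\cG(va)_k)$ has norm $O(\e^2)\le1/2$ on $\mathbf A$. Hence
\[
a=(1-\mathcal L)^{-1}a^0,\qquad b=b^0+\cG(va)
\]
are holomorphic in $(u_0,w_0)$ and solve the last two equations in \eqref{rec}. The first equation becomes
\begin{equation}\label{fix}
w_0=P_{>N}u_0-2\cG(va)_1 .
\end{equation}
By the second estimate of Lemma \ref{lem:key}, $\|\cG(va)_1\|_X\le C_{N,R}K^{-3/16}$ whenever $\|w_0\|_X<4\e$. For large $K$, Cauchy's estimates show that the right side of \eqref{fix} is a contraction of the ball $\|w_0\|_X\le2\e$, uniformly for $u_0\in\cO$. Its fixed point is holomorphic in $u_0$. When $u_0=0$ we get $a=b=0$ and $w_0=0$.

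By \eqref{s3}, with constants now depending on $K$,
\[
\|a_k\|_A+\|b_k\|_Z\le C\rho_k^2m_k\le Ck^C(\vartheta/2)^k(k!)^{1/3}.
\]
So $g$ is of class $0$. By \eqref{intertwine}, $\det g$ is independent of $x$, and $g(-\infty)=I$. Thus $\det g=1$. The approximation property in Definition \ref{def} follows from continuity in $u_0$ and the density of $X^\infty$. \qed

\section{Proof of Theorem \ref{th1}}

We begin with the factorization problem; compare \cite{SW,D1}. Let $\gamma=I+O(\la^{-1})$ be of class $j$, where $2\le j\le20$, and let $\Psi$ be entire of class $0$. Assume that both are symmetric with determinant $1$, so that their inverses have the same classes. A \emph{factorization} of $(\gamma,\Psi)$ is an entire matrix series $E$ of class $30$ such that
\[
G:=E\gamma\Psi^{-1}=I+O(\la^{-1}).
\]
Let $\cH$ be the Hilbert space of entire row vectors with orthonormal basis $(4\theta)^n(n!)^{-1/3}\la^n\mathbf e_i$, where $n\ge0$ and $i=1,2$. For $h\in\cH$ put $\omega h=\Pi_+(h\gamma^{-1})\gamma$. Then $\Pi_+\omega h=h$. Define
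\[
\Gamma h=\Pi_+\big((\omega h)\Psi^{-1}\big)\Psi=h+\Pi_+\big((\Pi_-\omega h)\Psi^{-1}\big)\Psi .
\]

\begin{lem}\label{lem:fact}
The operator $\Gamma-1$ is of trace class. Put $\tau=\det\Gamma$.
\begin{enumerate}
\item A factorization exists if and only if $\tau\ne0$. It is unique and symmetric, and $\det E=\det G=1$.
\item The quantities $\tau$, $\tau E$, $\tau G$ are given by absolutely convergent expansions in the coefficients of $\gamma$ and $\Psi$, which converge also when $\tau=0$. The series $\tau E$ and $\tau G$ are of classes $2$ and $j+2$. If $\gamma,\Psi$ have coefficients in $\B$, the expansions converge in $A$, $\B$, $\B$ respectively, with the same classes. All majorants depend only on the class bounds.
\end{enumerate}
\end{lem}

\begin{proof}
By the two product rules, $\Gamma-1$ maps entire series of class $3$ boundedly to entire series of class $1$. So its $2\times2$ matrix blocks are $O(2^{-m-n})$, and it is of trace class.

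If $\tau\ne0$, define $E$ by $cE=\Pi_+(h\gamma^{-1})$ with $h=\Gamma^{-1}(c\Psi)$, for constant rows $c$. Then $E$ is of class $2$, and
\begin{equation}\label{cG}
cG=(\omega h)\Psi^{-1}=c+O(\la^{-1}).
\end{equation}
Conversely, let $E$ be a factorization. The series $\det E=\det G$ is both entire and $1+O(\la^{-1})$, so it equals $1$. Suppose that $\Gamma h=0$ and put $f=\Pi_+(h\gamma^{-1})$. Then $fE^{-1}=f\gamma\Psi^{-1}G^{-1}$ is both entire and $O(\la^{-1})$. Hence $f=0$ and $h=\Pi_+(f\gamma)=0$, so $\tau\ne0$. For a second factorization, $E'E^{-1}=G'G^{-1}=I$ for the same reason. Symmetry follows from uniqueness.

For (2), expand $\tau$ and $\tau(\Gamma^{-1}-1)$ in minors of $\Gamma-1$, and expand each minor into products of entries. The terms from minors of size $l$ have total size at most $l!\,C^l2^{-cl^2}$ for some $c>0$. In the $(m,n)$ block of $\tau(\Gamma^{-1}-1)$ there is an additional factor $2^{-m-n}$. Hence $\tau\Gamma^{-1}(c\Psi)$ is of class $1$, which gives the stated classes. These estimates hold in the Banach algebra $A$ as well. Every product contributing to an off-diagonal entry contains an off-diagonal factor, and so is estimated in $Z$ by Lemma \ref{lem:prod}.
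\end{proof}

Let $(w_0,g)$ be any dressing pair for $u_0$, and let $w$ be the solution with datum $w_0$. For $|t|\le T$ we apply Lemma \ref{lem:fact} to
\[
\gamma=g|_{x=0},\qquad\Psi(x,t)=S(x,t)\cT_{w_0}(x,0).
\]
This gives $\tau(x,t)$ and $\Sigma=\{\tau=0\}$, and gives $E(x,t)$ and $G(x,t)$ outside $\Sigma$. We denote the coefficients of $G$ by $a_k,b_k$ as in \eqref{form}, and define
\begin{equation}\label{defu}
u=w+2b_1 .
\end{equation}
By Lemmas \ref{lem:S} and \ref{lem:fact}, these objects are continuous under convergence of dressing pairs. So identities between them need only be checked for smooth data.

\medskip
{\bf Step 1: the equation.} Let $u_0$ be smooth. Then $w$ is smooth by the bootstrap, and $\Psi_x=U_w\Psi$, $\Psi_t=V_w\Psi$. All derivatives of $\Psi$ are of class $0$, so $\tau$, $\tau E$ and $\tau G$ are smooth in $(x,t)$. Outside $\Sigma$,
\[
E_xE^{-1}=G_xG^{-1}+GU_wG^{-1},\qquad E_tE^{-1}=G_tG^{-1}+GV_wG^{-1}.
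\]
The left sides are entire. Applying $\Pi_+$ to the first identity gives $E_xE^{-1}=U_w+2b_1\sigma_1=U_u$. The matrix $V=E_tE^{-1}$ is a symmetric traceless cubic polynomial, so
\[
V=(-4\la^3+\la c_1)\sigma_3+(\la^2c_2+c_0)\sigma_1+\la c_3\sigma_1\sigma_3 .
\]
Since $V=GV_wG^{-1}+O(\la^{-1})$, the coefficient of $\la^4$ in $\det V$ equals that in $\det V_w$, which is zero. Thus $8c_1=c_2^2$. The compatibility condition $\partial_tU_u-V_x+[U_u,V]=0$ gives in turn
\[
c_2=-4u,\qquad c_3=2u_x,\qquad c_0=2u^3-u_{xx},\qquad u_t=\partial_xc_0 .
\]
So $u$ solves the mKdV equation outside $\Sigma$, and
\begin{equation}\label{laxE}
E_x=U_uE,\qquad E_t=V_uE,\qquad G_x=U_uG-GU_w .
\end{equation}
Passing to the limit, we obtain for all data
\begin{equation}\label{xflow}
\Psi(x,t)=\cT_{w(t)}(x,y)\Psi(y,t),\qquad E(x,t)=\cT_{u(t)}(x,y)E(y,t),
\end{equation}
the latter on intervals disjoint from $\Sigma_t$.

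\medskip
{\bf Step 2: spatial infinity.} By \eqref{intertwine}, $g(x)=\cT_{u_0}(x,0)\gamma\cT_{w_0}(x,0)^{-1}$. Hence $(\gamma,\Psi(x,t))$ has a factorization $E$ exactly when $(g(x),S(x,t))$ has a factorization $\wt E$. They give the same $G$, and
\begin{equation}\label{Etilde}
E=\wt E\,\cT_{u_0}(x,0).
\end{equation}
The second pair has coefficients in $\B$. So its determinant $\wt\tau(\cdot,t)$ is in $A$, the series $\wt\tau G$ and $\wt\tau\wt E$ have coefficients in $\B$, and all of these are continuous in $t$.

At $x=\pm\infty$ the matrices $g$ and $S$ are diagonal, so $\wt E=S$ is a factorization. Therefore $\wt\tau(\pm\infty,t)\ne0$, and $\Sigma$ is a compact subset of $\R\times[-T,T]$. At $t=0$ we have $S=\wt E=I$. Thus $\Sigma_0=\emptyset$, $u(0)=u_0$ and $E(0,0)=I$.

If $\Sigma_t=\emptyset$, then $\wt\tau$ is invertible in $A$ by Lemma \ref{lem:prod}. Hence $G(\cdot,t)$ has coefficients in $\B$, and $u(t)\in X$. More generally, let $\chi\in C_c^\infty$ equal $1$ near $\Sigma_{t_*}$, and put $\tau_*=\wt\tau(\cdot,t_*)$. Choose $0\le\chi_1\in C_c^\infty$, positive on $\Sigma_{t_*}$ and supported in $\{\chi=1\}$. Then $\wt\tau\,\overline{\tau_*}+\chi_1$ is invertible in $A$ for nearby times and nearby dressing pairs, and
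\begin{equation}\label{cut}
(1-\chi)b_1=(1-\chi)\,\overline{\tau_*}\,(\wt\tau\,\overline{\tau_*}+\chi_1)^{-1}\,\wt\tau b_1\in Z\subset X .
\end{equation}

\medskip
{\bf Step 3: the poles.} Fix $t$. The space $\cH$ is the direct sum of the $\Gamma$-invariant subspaces $\cH_\pm=\{h:h(-\la)\sigma_1=\mp h(\la)\}$. Accordingly $\tau=\tau_+\tau_-$. For smooth data, $\Psi_x=U_w\Psi$ gives
\[
(\partial_x\Gamma)h=-[(\omega h)\Psi^{-1}]_{-1}\,\sigma_3\Psi .
\]
The integrated form of this identity passes to the limit. So it holds for all data, and $\Gamma-1$ is $C^1$ in $x$ in trace norm. Put $c_\pm=(1,\mp1)$, and let $-\eta(x,h)$ be the first entry of $[(\omega h)\Psi(x)^{-1}]_{-1}$. By symmetry,
\begin{equation}\label{rankone}
(\partial_x\Gamma)h=\eta(x,h)\,c_\pm\Psi(x),\qquad h\in\cH_\pm .
\end{equation}
Taking the trace of $\Gamma^{-1}\partial_x\Gamma$ and using \eqref{cG}, we get
\begin{equation}\label{logtau}
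\partial_x\log\tau_\pm=-a_1\pm b_1,\qquad u=w+\partial_x\log(\tau_+/\tau_-)\qquad\text{outside }\Sigma .
\end{equation}

Let $x_0\in\Sigma_t$ and $y=x-x_0$. We claim that there are integers $N_\pm\ge0$ and constants $C_\pm\ne0$ such that
\begin{equation}\label{order}
\tau_\pm=y^{N_\pm}(C_\pm+o(1)),\qquad y\,\partial_x\log\tau_\pm\to N_\pm\qquad(y\to0).
\end{equation}
Fix a sign and restrict $\Gamma$ to $\cH_\pm$. For $h\in\cH_\pm$ and $\ell\in\cH_\pm^*$, consider the functions $\eta(x,h)$ and $\ell(c_\pm\Psi(x))$. Insert $\Psi(x)=\cT_{w(t)}(x,x_0)\Psi(x_0)$ and expand by \eqref{transfer}. By symmetry, the coefficient of $\la^n$ in $\cT_{w(t)}$ or in its inverse maps each $c\in\{c_+,c_-\}$ to a multiple of $c\sigma_3^n$. So both functions have the form $\sum_{n\ge0}z_n\varphi_n(y)$ on $\R$, where
\[
|z_n|\le C^{n+1}(n!)^{1/3},\qquad|\varphi_n(y)|\le\frac{C^{n+1}|y|^n}{n!}\ \text{ locally},\qquad\varphi_n(y)=\frac{y^n}{n!}(1+o(1)).
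\]
Such a function either vanishes on all of $\R$, or is asymptotic to a nonzero multiple of some $y^k$.

The first alternative is impossible if $0\ne h\in\ker\Gamma(x_0)$, or if $\ell\ne0$ and $\ell\circ\Gamma(x_0)=0$. Indeed, by \eqref{rankone} the operator $\Gamma(x)$ would then be singular for every $x$, contrary to Step 2. By Gaussian elimination we can choose a basis $h_1,\dots,h_d$ of the kernel, and a basis $\ell_1,\dots,\ell_d$ of the annihilator of the range, such that
\[
\eta(x,h_i)=y^{k_i}(1+o(1)),\qquad\ell_j(c_\pm\Psi(x))=y^{l_j}(1+o(1)),
\]
with $k_1<\dots<k_d$ and $l_1<\dots<l_d$.

Write $\Gamma=\left(\begin{smallmatrix}\Gamma_{11}&\Gamma_{12}\\\Gamma_{21}&\Gamma_{22}\end{smallmatrix}\right)$. In the domain we use the $h_i$ and the orthogonal complement of the kernel. In the target we use the $\ell_j$ and the orthogonal projection onto the range of $\Gamma(x_0)$. At $x_0$ the block $\Gamma_{22}$ is invertible and the other blocks vanish. So $\tau_\pm$ is a nonvanishing $C^1$ multiple of $\det Q$, where $Q=\Gamma_{11}-\Gamma_{12}\Gamma_{22}^{-1}\Gamma_{21}$. By \eqref{rankone}, row $j$ of $\partial_x\Gamma_{12}$ is $O(|y|^{l_j})$, and column $i$ of $\partial_x\Gamma_{21}$ is $O(|y|^{k_i})$. Hence
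\[
\partial_xQ_{ji}=y^{k_i+l_j}(1+o(1)),\qquad Q_{ji}=\frac{y^{k_i+l_j+1}}{k_i+l_j+1}(1+o(1)).
\]
The Cauchy determinant $\det\big((k_i+l_j+1)^{-1}\big)$ is nonzero. This proves \eqref{order}, with $N_\pm=\sum_i(k_i+l_i+1)$.

It follows that $\Sigma_t$ is discrete, hence finite, and that $y(u-w)\to n=N_+-N_-$. Suppose that $n=0$. Then $\tau_+/\tau_-$ has a finite nonzero limit, so a primitive of $u(t)$ has a finite limit as $x\uparrow x_0$. By \eqref{xflow} and \eqref{transfer}, $E(x,t)$ converges in class $3$ as $x\uparrow x_0$. The limit is a factorization at $x_0$, which contradicts $\tau(x_0,t)=0$. Thus $n\ne0$.

\medskip
{\bf Step 4: comparison with the local solution.} Suppose that $\Sigma_t=\emptyset$ on a compact interval $J\ni0$. Then $u\in C(J;X)$ by Step 2. For smooth data, \eqref{laxE} and the bootstrap give $u\in C(J;X^\infty)$, so $u$ is the solution of \eqref{eq:mkdv} by Step 1. In general, Step 2 shows that $u$ is a limit in $C(J;X)$ of such solutions. It is then the solution by Lemma \ref{lem:lwp}.

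Let $t_1\le T$ be the first positive time with $\Sigma_{t_1}\ne\emptyset$, if there is one. We claim that
\begin{equation}\label{Hsigma}
\|u(t)\|_{H^\sigma}\to\infty\quad\text{as }t\uparrow t_1,\qquad\sigma>-1/2 .
\end{equation}
Otherwise some weak limit in $H^\sigma$ agrees with $u(t_1)$ outside $\Sigma_{t_1}$. It has a continuous primitive, whereas by Step 3 the primitives of $u(t_1)$ are unbounded near $\Sigma_{t_1}$. This proves \eqref{Hsigma}, and \eqref{embed} gives $t_1=T_+$. Negative times are treated in the same way.

\medskip
{\bf Step 5: independence of the choices.} Let $(w_0,g)$ be a dressing pair for $u_0$ of class $10$, and let $(w_0^*,g^*)$ be one given by Proposition \ref{prop:main}. First let $u_0$ be smooth. Then $(w_0,(g^*)^{-1}g)$ is a dressing pair for $w_0^*$, whose solution exists on $[-T,T]$. By Step 4 the singular set of this pair is empty. By \eqref{laxE} its factorization is $\Psi^*$. This means that
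\[
H:=\Psi^*(\gamma^*)^{-1}\gamma\Psi^{-1}=I+O(\la^{-1}).
\]
By approximation the same holds for all $u_0$. Since $E\gamma\Psi^{-1}=E\gamma^*(\Psi^*)^{-1}H$, the two pairs give the same $\Sigma$ and the same $E$. By \eqref{xflow} they give the same $u$.

A dressing pair for a larger time is also one for $T$. Changing $T$ only conjugates the matrix of $\Gamma$ by a diagonal matrix, and this does not affect the expansions of $\tau$ and $\tau E$. So $\Sigma$, $E$ and $u$ are well defined for all $u_0\in X$ and all $t\in\R$.

\medskip
{\bf Step 6: conclusion.} Part (1) was proved in Steps 2 and 3, and the first assertion of (2) in Step 4. Part (3) follows from \eqref{defu}, \eqref{cut} and the holomorphy in Proposition \ref{prop:main} and Lemma \ref{lem:S}.

Let $\Sigma_{t_1}=\emptyset$ and $T>|t_1|+|t|$. Take $\e$ in Proposition \ref{prop:main} so small that $\|w(t_1)\|_X<\e_T$. By Step 2 and \eqref{laxE}, $(w(t_1),G(\cdot,t_1))$ is a dressing pair of class $4$ for $u(t_1)$. Its factorization problem at $(x,t)$ is that of
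\[
\big(G(0,t_1),\ \Psi(x,t_1+t)\Psi(0,t_1)^{-1}\big).
\]
A series $E'$ solves this problem exactly when $E'E(0,t_1)$ solves the original one at $(x,t_1+t)$, and they give the same $G$. This proves (2).

Outside $\Sigma$, the matrix $E|_{\la=0}$ commutes with $\sigma_1$ and has determinant $1$. Let $\phi$ and $\phi^{-1}$ be its eigenvalues on $(1,1)^{\mathsf T}$ and $(1,-1)^{\mathsf T}$. By \eqref{xflow}, $u=\partial_x\log\phi$. For small smooth data, \eqref{laxE} at $\la=0$ gives \eqref{phi}. The functions $\tau$ and $\tau\phi$ are jointly continuous and holomorphic in $u_0\in\cO$, and $\tau=1$ at $u_0=0$. So $\phi$ is meromorphic on each $\cO$, hence on $X$. This proves (4) and completes the proof of Theorem \ref{th1}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion is \eqref{Hsigma}. Let $\sigma=-\frac12+\frac1{8p}$. By \cite[Theorem 1.1]{HKV}, the flow of either real equation extends from Schwartz data to a continuous map $\R\times H^\sigma\to H^\sigma$. By density and \eqref{embed}, it agrees with the $X$ solution on $(T_-,T_+)$. So the $H^\sigma$ norm cannot blow up in finite time, and $T_\pm=\pm\infty$.
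\end{proof}

\section{Blow-up}

In this section we prove Theorems \ref{th2} and \ref{th3}.

\begin{proof}[Proof of Theorem \ref{th2}]
By Step 1 of Section 5, $w$ and $\tau_\pm$ are smooth, and $u$ solves the equation outside $\Sigma$. By \eqref{logtau} and \eqref{laxE},
\[
\partial_x^2\log(\tau_+\tau_-)=-2\partial_xa_1=w^2-u^2 .
\]
Comparing the coefficients of $(x-x_0)^{-2}$ gives $N_++N_-=n^2$, that is, $N_\pm=n(n\pm1)/2$. By the Malgrange preparation theorem \cite[Theorem 7.5.5]{Ho}, near $(x_0,t_0)$ the function $\tau_\pm$ is a nonvanishing smooth function times a monic polynomial in $x$ of degree $N_\pm$, with coefficients smooth in $t$. Now (1) follows from \eqref{logtau}.

For (2), fix $T$ and a disc $\Delta\subset\C$ centred at $0$, and choose $\cO\supset\Delta u_0$. Let $F(x,t,z)$ be either of the functions $\tau_\pm(x,t;zu_0)$. It is smooth, holomorphic in $z$, and equal to $1$ at $z=0$. For each $m\ge1$, the set $\{\partial_z^{m-1}F=0\ne\partial_z^mF\}$ is a countable union of smooth graphs $z=f(x,t)$. For each graph, let $B$ be the set of $(x,t)$ such that $F(x,t,\cdot)$ has a zero of order exactly $m$ at $f(x,t)$. Every zero of $F$ arises in this way. We discard the critical values of all the maps $f$, and the images under $f$ of those points of $B$ which are not density points. By the theorems of Sard and Lebesgue, only a null set of $z$ is discarded.

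Let $z$ be a remaining value and $F(x_0,t_0,z)=0$, with corresponding $m,f,B$. For $j<m$, the smooth function $(\partial_z^jF)(x,t,f(x,t))$ vanishes on $B$. It therefore vanishes to infinite order at the density point $(x_0,t_0)$. Taylor's formula gives
\[
F(x_0+y,t_0+t,z)=c\,L(y,t)^m+O\big((|y|+|t|)^{m+1}\big),\qquad c\ne0,
\]
where $L=df(x_0,t_0):\R^2\to\C$ is invertible. So the zero is isolated and $m=N_\pm$. Moreover, $\delta^{-N_\pm}\tau_\pm(x_0+\delta y,t_0+\delta^3t)$ converges in $C^\infty_{\rm loc}$ to a nonzero multiple of $y^{N_\pm}$ as $\delta\to0$. Hence $\delta u(x_0+\delta y,t_0+\delta^3t)\to n/y$ in $C^\infty_{\rm loc}(\{y\ne0\})$. The limit must solve the mKdV equation, so $n^3=n$ and $n=\pm1$.

Thus $N_++N_-=1$, and there is a single pole $x_1(t)$, which is smooth. The invertibility of $L$ means that $\Im\dot x_1(t_0)\ne0$. The $L^\infty$ rate follows, since $u$ is bounded away from the poles by \eqref{cut}. Finally we let $T$ and $\Delta$ increase along a sequence.
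\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
By the symmetry $(x,t)\mapsto(-x,-t)$ it suffices to treat $T_+$. For a Schwartz function $f$ we have
\begin{equation}\label{wide}
\|\delta f(\delta\,\cdot)\|_{\gFL^s_{r,q}}\les\delta^{1/r'},\qquad0<\delta\le1 .
\end{equation}
Hence the functions $u_0\in C_c^\infty$ with $\int u_0=0$ are dense. Fix one, supported in $[-L,L]$. We construct $v_0$ arbitrarily close to $u_0$ in $\gFL^s_{r,q}$, such that $T_+<\infty$ on an $X$-neighbourhood of $v_0$. It is obtained by adding a wide and distant complex soliton through a Darboux transformation (see \cite{TU}).

Let $\delta$ be small and put
\[
\kappa=\delta e^{i\pi/4},\qquad t_1=\delta^{-3}/8,\qquad T=t_1+2,\qquad R\ge\delta^{-2}.
\]
Take a dressing pair $(w_0,g)$ for $u_0$ from Proposition \ref{prop:main}. Let $\psi=E(x,t)|_{\la=\kappa}\psi^0$, $\zeta=\psi_2/\psi_1$ and $m=(1+\zeta)/(1-\zeta)$. We choose the constant column $\psi^0$ so that
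\begin{equation}\label{zeta0}
\zeta(x,0)=\exp\big(-2\kappa(x+R)-8\kappa^3t_1\big)\qquad\text{for }x\le-L .
\end{equation}
Define $v_0=u_0-\kappa(m-m^{-1})|_{t=0}$.

\smallskip
$\bullet$ \emph{The datum $v_0$ is close to $u_0$.} With $y=\delta(x+R)$, the exponent in \eqref{zeta0} is $-2e^{i\pi/4}(y+i/2)$. This line meets the imaginary axis only at $-i\sqrt2$, so $\zeta\ne\pm1$ for $x\le-L$. There $v_0=\delta f(y)$, where
\[
f(y)=-2e^{i\pi/4}/\sinh\big(2e^{i\pi/4}(y+i/2)\big)
\]
is a Schwartz function. At $t=0$ we have $m'=2u_0m-\kappa(m^2-1)$ and $m(-L)=1+O(\delta)$. Hence $m=\exp(2\int_{-L}^xu_0)+O(\delta)$ in every $C^k([-L,L])$. Since $\int u_0=0$, we get $\zeta=c\,e^{-2\kappa(x-L)}$ for $x\ge L$, with $c=O(\delta)$. So $m(\cdot,0)$ is finite and nonzero, it tends exponentially to $\pm1$ at $\pm\infty$, and $v_0$ is a Schwartz function. Moreover,
\[
\|v_0-u_0-\delta f(\delta(\cdot+R))\|_{W^{k,1}}\le C_k\delta\qquad\text{for every }k .
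\]
By \eqref{wide}, $v_0\to u_0$ in $\gFL^s_{r,q}$ as $\delta\to0$, uniformly in $R\ge\delta^{-2}$.

\smallskip
$\bullet$ \emph{The continuation of $v_0$.} At points outside $\Sigma(u_0)$ where $m\ne0,\infty$, put
\[
J=\frac12\begin{pmatrix}m+m^{-1}&m^{-1}-m\\ m-m^{-1}&-m-m^{-1}\end{pmatrix},\qquad D=(1-\kappa^2\la^{-2})^{-1/2}(I-\kappa\la^{-1}J).
\]
Then $J^2=I$ and $J\psi=\psi$. The series $D$ is symmetric and of class $0$, and $\det D=1$. The series
\[
E^\sharp=DE\,D(0,0)^{-1}=\frac{(\la-\kappa J)\,E\,(\la+\kappa J(0,0))}{\la^2-\kappa^2}
\]
is entire. Indeed, the numerator vanishes at $\la=\kappa$ because $I+J(0,0)$ has range $\C\psi^0$, and it vanishes at $-\kappa$ by symmetry. We also have $E^\sharp D(0,0)\gamma\Psi^{-1}=DG=I+O(\la^{-1})$. The computation of Step 1 in Section 5, at $t=0$, shows that $(w_0,D(\cdot,0)g)$ is a dressing pair of class $1$ for $v_0$. Its factorization is $E^\sharp$. By Step 5, the points under consideration lie outside $\Sigma(v_0)$. Since $E^\sharp=JEJ(0,0)$ at $\la=0$, at these points
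\begin{equation}\label{phisharp}
\phi(x,t;v_0)=\frac{m(x,t)}{m(0,0)\,\phi(x,t;u_0)} .
\end{equation}

\smallskip
$\bullet$ \emph{A stable singularity.} Fix $\delta$, and consider the square $\mathcal Q=\{|x+R|\le1,\ |t-t_1|\le1\}$. For large $R$ it is disjoint from $\Sigma(u_0)$. By \eqref{Etilde}, $\psi(x,t)=\wt E(x,t)|_{\la=\kappa}\psi(x,0)$. By Step 2 and Lemma \ref{lem:S}, $\wt E|_{\la=\kappa}\to e^{-4\kappa^3t\sigma_3}$ as $x\to-\infty$, uniformly for $|t|\le T$. Therefore, as $R\to\infty$,
\[
\zeta(x,t)=\exp\big(-2\kappa(x+R)+8\kappa^3(t-t_1)\big)+o(1)\qquad\text{uniformly on }\mathcal Q .
\]
The exponent has modulus less than $1$ on $\mathcal Q$. It is an invertible real-linear function of $(x+R,t-t_1)$, because $\kappa^2\notin\R$. So for large $R$ the function $m$ is finite and nonzero on $\partial\mathcal Q$, with winding number $\pm1$. The function $\phi(\cdot\,;u_0)$ is continuous and nonzero on all of $\mathcal Q$. By \eqref{phisharp}, $\phi(\cdot\,;v_0)$ has nonzero winding number along $\partial\mathcal Q$.

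By Theorem \ref{th1}(4), the same is true of $\phi(\cdot\,;v)$ for all $v$ near $v_0$ in $X$. Such a function cannot be continuous and nonzero on all of $\mathcal Q$. Hence $\Sigma(v)$ meets $\mathcal Q$, and $T_+(v)\le t_1+1$ by Theorem \ref{th1}(2).
\end{proof}

\end{document}
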